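# Mutation invariance of the Ozsváth–Szabó $\tau$-invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the invariant $\tau$ of knots and links is preserved by Conway mutation. We view the two sides of a Conway sphere as the two vertices of a singular link, and show that the diagonals of any square of resolutions differ by two band moves. The argument applies to every integer-valued concordance homomorphism that is bounded by the slice genus and ignores orientation.

## Introduction

A *Conway mutation* cuts a link along a sphere meeting it in four points, gives one side a half-turn, and glues it back. Polynomial invariants such as the Alexander and Jones polynomials do not detect this operation [LM]. It can nevertheless change the concordance class of a knot [Ke, KiL] and its slice genus [KmL]. The best-known example is the Conway knot, which is not slice although it is a mutant of a slice knot [Pi].

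Homological invariants behave in various ways. Bigraded knot Floer homology distinguishes some mutants [OS2]. Its $\delta$-graded version does not, as conjectured by Baldwin and Levine [BL] and proved by Zibrowius [Zi]. Kotelskiy, Watson and Zibrowius [KWZ] used immersed curves to prove that Rasmussen's invariant is preserved. These results do not cover the concordance invariant $\tau$ of Ozsváth–Szabó [OS1] and Rasmussen [Ra], which depends on the Alexander filtration. To our knowledge, whether $\tau$ is preserved has remained open. See [OSS1, Chapter 17] for the problems on mutation in knot Floer homology, and [LC] for results on highly twisted families.

Our setting resembles that of Audoux's singular link Floer homology [Au]. There, a link with rigid double points is studied through its cube of resolutions. Each edge of the cube carries a filtered wall-crossing map, from the positive resolution to the negative one. The construction depends on an orientation of each double point, but reversing all these orientations at once only changes the gradings of the resulting homology.

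We consider resolutions with arbitrary tangles in place of the two crossings. Mutation then amounts to turning one vertex over, and turning all the vertices over is a symmetry. We obtain the following result.

**Theorem 1.** *If $K$ and $K'$ are mutant knots in $S^3$, then $\tau(K)=\tau(K')$. The same holds for mutant oriented links.*

A mutation is called *positive* if the rotated tangle fits back with its own orientation. Otherwise it is *negative*, and all the components of that tangle are reversed. We write $L^r$ for the reverse of a link $L$, and $\ell(L)$ for its number of components. The smooth concordance group is $\mathcal C$, and the smooth slice genus is $g_4$. For knots, Theorem 1 is a case of a more general statement.

**Theorem 2.** *Let $\varphi\colon\mathcal C\to\mathbb R$ be a homomorphism with $|\varphi|\le g_4$, and let $K,K'$ differ by a mutation. Suppose that the mutation is positive, or that $\varphi(J^r)=\varphi(J)$ for all knots $J$. Then*
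$$|\varphi(K)-\varphi(K')|\le \tfrac12 .$$
*In particular, $\varphi(K)=\varphi(K')$ if $\varphi$ takes integer values.*

This also gives the mutation invariance of $\upsilon=\Upsilon(1)$, of $\Upsilon(2/n)$ for all $n\ge2$, and of the instanton invariant $\tau^\sharp$.

We now recall what is needed about $\tau$. Fix a coefficient field. A knot $K$ determines a finite-dimensional complex $\widehat{CF}(K)$ with a Maslov grading and an Alexander filtration. Its homology is one-dimensional and lies in Maslov grading $0$. The integer $\tau(K)$ is the lowest filtration level containing a cycle that generates this homology. We use two published facts.

- **(A)** [OS1] The map $\tau\colon\mathcal C\to\mathbb Z$ is a homomorphism. It satisfies $|\tau|\le g_4$ and $\tau(K^r)=\tau(K)$.
- **(B)** [Ca], see also [CC]. The invariant $\tau$ extends to an integer-valued invariant of oriented links. This extension is additive under any connected sum and satisfies $\tau(L^r)=\tau(L)$. If an oriented band move turns $L$ into $L'$ and $\ell(L')=\ell(L)+1$, then $\tau(L)\le\tau(L')\le\tau(L)+1$.

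Fact (B) is needed only for the statements about links.

In Section 1 we describe squares of resolutions and prove our one geometric ingredient.

**Proposition 3.** *Choose two tangles on each side of a Conway sphere, and let $L_{ij}$, for $i,j\in\{0,1\}$, be the four resulting links. Then suitable connected sums $L_{00}\#L_{11}$ and $L_{01}\#L_{10}$ differ by two oriented band moves.*

The bands come from the standard cobordism between the closure of a product and the connected sum of the closures. Brandenbursky [Br] used that cobordism to construct quasi-morphisms on braid groups. Here we apply it to tangles which factor through a single strand, so that both ends of the cobordism are connected sums.

In Section 2 we deduce that, as far as $\tau$ is concerned, tangle replacements behave like crossing changes. Section 3 adds the symmetry of mutation and proves Theorems 1 and 2. Section 4 contains applications, examples showing that the estimates are sharp, and two questions.

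## 1. Tangle description for mutant links

### 1.1. Tangles and resolutions

Write $S^3=\mathbb R^3\cup\{\infty\}$. Let $B_0$ be the closed unit ball and $B_\infty$ the closure of its complement. Let
$$P=\{(\pm1,\pm1,0)/\sqrt2\}\subset\partial B_0 ,$$
and fix a sign function $\varepsilon\colon P\to\{\pm1\}$ taking each value twice.

An *inner tangle* is a compact oriented $1$-manifold, properly embedded in $B_0$, with oriented boundary $(P,\varepsilon)$. An *outer tangle* is such a manifold in $B_\infty$, with oriented boundary $(P,-\varepsilon)$. Tangles are taken to be radial near $P$, and they may have closed components. An inner tangle $T$ and an outer tangle $R$ form an oriented link $T\cup R$. Any link with a Conway sphere can be put in this form.

One can picture $B_0$ and $B_\infty$ as two rigid four-valent vertices joined by four edges. The link $T\cup R$ is then a *resolution* of this graph. Two inner tangles $T_0,T_1$ and two outer tangles $R_0,R_1$ give a *square of resolutions*
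$$L_{ij}=T_i\cup R_j,\qquad i,j\in\{0,1\}.$$

Let $\rho$ be the half-turn of $S^3$ about one of the three coordinate axes. It preserves both balls and acts on $P$ as a double transposition. A double transposition preserves each of the three partitions of $P$ into two pairs. Hence $\varepsilon\circ\rho=\pm\varepsilon$. For an inner or outer tangle $X$, set
$$
X^{*}=\begin{cases}\rho(X)&\text{if }\varepsilon\circ\rho=\varepsilon,\\[2pt] \rho(X)^r&\text{if }\varepsilon\circ\rho=-\varepsilon.\end{cases}
$$
The tangle $X^*$ has the same oriented boundary as $X$, and $X^{**}=X$. The *mutant* of $T\cup R$ is $T^*\cup R$. The two cases are positive and negative mutation, respectively.

### 1.2. Exchanging the diagonals

An *$(m,n)$-tangle* is a tangle in a cylinder $D^2\times I$, with $m$ standard endpoints at the bottom and $n$ at the top. The product $\alpha\beta$ is obtained by placing $\beta$ above $\alpha$.

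Suppose that the top and bottom of $\alpha$ match, including orientations. Its *closure* $\operatorname{cl}(\alpha)$ is formed by joining them with nested arcs on the right. Sliding one factor along these arcs gives
$$\operatorname{cl}(\alpha\beta)=\operatorname{cl}(\beta\alpha)\tag{1}$$
whenever $\alpha$ is an $(m,n)$-tangle and $\beta$ is a matching $(n,m)$-tangle.

The next lemma is standard.

**Lemma 1.1.** *Let $n\ge1$. Let $\alpha$ and $\beta$ be $(n,n)$-tangles whose tops and bottoms all carry the same sequence of upward and downward orientations. Then $n-1$ oriented band moves turn $\operatorname{cl}(\alpha\beta)$ into a connected sum of $\operatorname{cl}(\alpha)$ and $\operatorname{cl}(\beta)$.*

*Proof.* For $n=1$, the link $\operatorname{cl}(\alpha\beta)$ is already such a connected sum.

Let $n\ge2$. Let $\alpha'$ be the $(n-1,n-1)$-tangle obtained by joining the rightmost top and bottom endpoints of $\alpha$ with an arc on the right. Define $\beta'$ likewise. Then $\operatorname{cl}(\alpha')=\operatorname{cl}(\alpha)$ and $\operatorname{cl}(\beta')=\operatorname{cl}(\beta)$.

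In the diagram of $\operatorname{cl}(\alpha\beta)$, consider the horizontal level between $\alpha$ and $\beta$. At this level, the rightmost strand joining $\alpha$ to $\beta$ is adjacent to the innermost closing arc. These two arcs have opposite directions, so the flat horizontal band between them defines an oriented band move.

The move joins their lower halves, which closes the last strand of $\alpha$. It also joins their upper halves, which closes the last strand of $\beta$. The result is $\operatorname{cl}(\alpha'\beta')$, and the lemma follows by induction. $\square$

*Proof of Proposition 3.* Fix $p\in P$. Choose a small ball $N$ centred at $p$ which meets $\partial B_0$ in a disc and meets all four links $L_{ij}$ in the same radial arc.

Identify the closure of $S^3\setminus N$ with $D^2\times[-1,1]$, preserving orientation, so that:

- the parts lying in $B_0$ and $B_\infty$ become the lower and upper halves;
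- the ends of the radial arc become the centres of the bottom and top discs;
- the three remaining points of $P$ become the standard points of $D^2\times\{0\}$.

We use the same identification for all four links. Each $T_i$ becomes a $(1,3)$-tangle and each $R_j$ becomes a $(3,1)$-tangle. Gluing back $N$ with its unknotted arc is the closure operation. Together with (1), this gives
$$L_{ij}=\operatorname{cl}(T_iR_j)=\operatorname{cl}(R_jT_i).$$

Consider the $(3,3)$-tangles
$$\alpha=R_0T_0,\qquad\beta=R_1T_1 .$$
The orientations at their tops and bottoms are all prescribed by $\varepsilon$ on $P\setminus\{p\}$. By Lemma 1.1, two oriented band moves turn $\operatorname{cl}(\alpha\beta)$ into a connected sum
$$\operatorname{cl}(\alpha)\#\operatorname{cl}(\beta)=L_{00}\#L_{11}.$$

On the other hand, (1) gives
$$\operatorname{cl}(\alpha\beta)=\operatorname{cl}(R_0T_0R_1T_1)=\operatorname{cl}\big((T_0R_1)(T_1R_0)\big).$$
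Both $T_0R_1$ and $T_1R_0$ are $(1,1)$-tangles. So $\operatorname{cl}(\alpha\beta)$ is itself a connected sum $L_{01}\#L_{10}$. $\square$

## 2. Wall-crossing for tangle replacements

### 2.1. Definition

Call two inner tangles *compatible* if their arcs pair the points of $P$ in the same way and they have the same number of closed components. For example, a positive and a negative crossing are compatible. So are $T$ and $T^*$, because $\rho$ preserves every pairing of $P$.

If $T_0$ and $T_1$ are compatible, then
$$\ell(T_0\cup R)=\ell(T_1\cup R)\tag{2}$$
for every outer tangle $R$.

Fix such a pair. The *derivative* of an invariant $\varphi$ along this pair is the function
$$\partial\varphi(R)=\varphi(T_1\cup R)-\varphi(T_0\cup R).$$
If $\varphi$ is defined only for knots, we restrict to those $R$ for which both links are knots. When $T_1$ and $T_0$ are the positive and negative crossings, $\partial\varphi$ is Vassiliev's extension of $\varphi$ to links with one double point.

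### 2.2. Statement

**Theorem 2.1.** *Let $T_0,T_1$ be compatible inner tangles and let $R_0,R_1$ be outer tangles.*

1. *Suppose that the four links $L_{ij}$ are knots. For every homomorphism $\varphi\colon\mathcal C\to\mathbb R$ with $|\varphi|\le g_4$,*
$$|\partial\varphi(R_0)-\partial\varphi(R_1)|\le1 .$$
2. *For any numbers of components, $|\partial\tau(R_0)-\partial\tau(R_1)|\le1$.*

*Proof.* By definition,
$$\partial\varphi(R_0)-\partial\varphi(R_1)=\varphi(L_{10})+\varphi(L_{01})-\varphi(L_{00})-\varphi(L_{11}).\tag{3}$$

In case 1, the right-hand side equals $\varphi(L_{01}\#L_{10})-\varphi(L_{00}\#L_{11})$. Proposition 3 gives a connected oriented cobordism of Euler characteristic $-2$ between these two knots. This cobordism has genus one. The difference of their concordance classes therefore has slice genus at most one, and the inequality follows.

In case 2, set $f(L)=2\tau(L)-\ell(L)+1$. By (B), the invariant $f$ is additive under connected sum and changes by $\pm1$ under an oriented band move. Applying (3) to $f$ and using Proposition 3, we get
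$$|\partial f(R_0)-\partial f(R_1)|\le2 .$$
By (2), we have $\partial f=2\,\partial\tau$. $\square$

### 2.3. Filtered maps

Since $\partial\tau$ takes integer values, Theorem 2.1 has the following consequence.

**Corollary 2.2.** *For every compatible pair $T_0,T_1$, there is an integer $d$ such that, for all outer tangles $R$,*
$$d\le\tau(T_1\cup R)-\tau(T_0\cup R)\le d+1 .$$

In particular, a given replacement cannot raise $\tau$ in one link and lower it in another. For the two crossings one has $d=0$, which is the usual crossing change inequality.

The corollary can be restated in terms of wall-crossing maps. Suppose that $K_i=T_i\cup R$ are knots. As a filtered graded complex, $\widehat{CF}(K_i)$ is the direct sum of an acyclic complex and a single generator at level $\tau(K_i)$. Send generator to generator, and send the acyclic summand to zero. This gives grading-preserving quasi-isomorphisms
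$$\widehat{CF}(K_1)\to\widehat{CF}(K_0),\qquad \widehat{CF}(K_0)\to\widehat{CF}(K_1),$$
which shift the filtration by at most $-d$ and $d+1$, respectively. For a crossing change, the first has the same direction and degree as the map in [Au]. We do not claim that these maps are canonical.

## 3. Algebraic properties

From now on, $T_0=T$ and $T_1=T^*$. We write $L=T\cup R$ and $L'=T^*\cup R$.

### 3.1. Symmetries

Take $R_0=R$ and $R_1=R^*$, so that each of the two vertices can be turned over.

**Lemma 3.1.** *Up to isotopy, the square of resolutions $(L_{ij})$ is*
$$\begin{pmatrix}L&L'\\ L'&L\end{pmatrix}\ \text{for a positive mutation},\qquad \begin{pmatrix}L&(L')^r\\ L'&L^r\end{pmatrix}\ \text{for a negative one}.$$

*Proof.* By definition, $L_{00}=L$ and $L_{10}=L'$. In the positive case,
$$L_{11}=\rho(T)\cup\rho(R)=\rho(L),\qquad L_{01}=T\cup\rho(R)=\rho(L').$$
In the negative case, the same computation gives $L_{11}=\rho(L)^r$ and $L_{01}=\rho(L')^r$. Finally, $\rho$ is a rotation of $S^3$, so it is isotopic to the identity. $\square$

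Combining this lemma with Proposition 3 gives a purely geometric statement.

**Proposition 3.2.** *Let $K$ and $K'$ be knots which differ by a mutation. If the mutation is positive, two oriented band moves turn $K\#K$ into $K'\#K'$. If it is negative, two oriented band moves turn $K\#K^r$ into $K'\#(K')^r$.*

### 3.2. Vanishing

*Proof of Theorem 2.* Write $K=T\cup R$ and $K'=T^*\cup R$. By Lemma 3.1, all four resolutions are knots. Under either hypothesis of the theorem, that lemma gives
$$\partial\varphi(R)=\varphi(K')-\varphi(K),\qquad \partial\varphi(R^*)=\varphi(K)-\varphi(K').$$
Part 1 of Theorem 2.1 now reads $2\,|\varphi(K')-\varphi(K)|\le1$. An integer of absolute value at most $\frac12$ is zero. $\square$

*Proof of Theorem 1.* For knots, apply Theorem 2 and (A).

For links, Lemma 3.1 and the reversal invariance in (B) give $\partial\tau(R^*)=-\partial\tau(R)$. Part 2 of Theorem 2.1 then yields $2\,|\tau(L')-\tau(L)|\le1$. Hence $\tau(L')=\tau(L)$. $\square$

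The mutation is not required to preserve the components of the link, and both tangles may contain closed components.

**Remark 3.3.** The orientation hypothesis in Theorem 2 is necessary for mutation invariance. Any knot $K$ can be written as $T\cup R$, where $R$ consists of two trivial arcs and $R^*=R$. By Lemma 3.1, a negative mutation then turns $K$ into $K^r$. Thus a homomorphism $\mathcal C\to\mathbb Z$ bounded by $g_4$ is mutation invariant *if and only if* it is invariant under reversal.

## 4. Computations

### 4.1. Other invariants

Each invariant in the table is a concordance homomorphism, is bounded in absolute value by $g_4$, and ignores orientation. The last column is the conclusion of Theorem 2.

| Invariant | Values | Change under a mutation |
|---|---|---|
| $\tau$ | $\mathbb Z$ | $0$ |
| $\frac n2\Upsilon(2/n)$, $n\ge2$ | $\mathbb Z$ | $0$ |
| instanton invariant $\tau^\sharp$ | $\mathbb Z$ | $0$ |
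| Rasmussen's $s/2$ | $\mathbb Z$ | $0$ (first proved in [KWZ]) |
| $\Upsilon(t)/t$, $0<t\le1$ | $\mathbb R$ | at most $\frac12$ |

The properties of $\Upsilon$ are proved in [OSS2]. To check integrality, use Livingston's description [Li], by which $\Upsilon_K(t)=-\big(tj+(2-t)i\big)$ for some integers $i,j$ depending on $K$ and $t$. At $t=2/n$ this gives
$$\tfrac n2\Upsilon_K(2/n)=-j-(n-1)i\in\mathbb Z .$$
The invariant $\tau^\sharp$ is defined in [BS], and its integrality is proved in [GLW].

Theorem 1 also has a consequence for contact structures.

**Corollary 4.1.** *Let $K$ and $K'$ be mutant knots, both fibered. The open book of $K$ supports the tight contact structure on $S^3$ if and only if the open book of $K'$ does.*

*Proof.* The two knots have the same Alexander polynomial. Being fibered, they have the same genus. By a theorem of Hedden [He], a fibered knot supports the tight structure exactly when $\tau$ equals its genus. Now apply Theorem 1. $\square$

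### 4.2. Sharpness

*The constant in Theorem 2.1 is optimal.* In the closed $2$-braid $\sigma^a\sigma^b$, take $\sigma^a$ as the inner tangle and change $a$ from $-1$ to $1$. For $b=0$, both knots are trivial and $\partial\tau=0$. For $b=2$, the unknot becomes the positive trefoil and $\partial\tau=1$.

*The cobordism in Proposition 3.2 cannot be replaced by a concordance.* The Conway knot $C$ is a positive mutant of a slice knot [Pi], so the proposition gives $g_4(C\#C)\le1$. Donatone, Kegel, Lewark and Truöl [DKLT] proved that $C$ has infinite order in $\mathcal C$. Therefore
$$g_4(C\#C)=1 .$$

*Four points cannot be replaced by six.* The half-turn of a $3$-braid about its vertical axis exchanges $\sigma_1$ and $\sigma_2$. Apply it to the first factor of $\sigma_1^{-2}\cdot\sigma_1^3\sigma_2$, whose closure is the unknot. The result is $\sigma_2^{-2}\cdot\sigma_1^3\sigma_2$, whose closure is the positive trefoil.

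Our method needs both a genus bound and integrality, so it does not reach all concordance invariants from knot Floer homology. It leaves the following questions unanswered.

**Question 1.** Do mutant knots have the same $\Upsilon(t)$ for every $t$?

**Question 2.** Are the full knot Floer complexes of mutant knots always locally equivalent?
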